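\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\im}{Im}

\title{On the realization of homology classes by symplectic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

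\begin{document}

\begin{abstract}
We show that a homology class of even codimension at least four in a closed symplectic manifold has a positive multiple represented by a symplectic submanifold if and only if its symplectic volume is positive. This proves a conjecture of L\^e in all codimensions other than two, where it is false.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Realizing homology classes}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. By a theorem of Thom \cite{Thom}, every class $A\in H_{2d}(M,\Z)$ has a positive multiple which is the fundamental class of a closed embedded submanifold. This submanifold can be symplectic, and oriented by $\omega^d$, only if the volume $\langle\omega^d,A\rangle$ is positive. L\^e has conjectured that there is no other obstruction \cite[Conjecture 1]{Le}.

\begin{conj}\label{conj}
If $A\in H_{2d}(M,\Z)$ satisfies $\langle\omega^d,A\rangle>0$, then a positive multiple of $A$ is the class of a symplectic submanifold of $M$.
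\end{conj}

When $[\omega]$ is the first Chern class of a line bundle $L$, Donaldson \cite{Donaldson} realized multiples of the powers of $[\omega]$, and Auroux \cite{Auroux1} realized the top Chern class of $E\otimes L^k$ for any vector bundle $E$ and $k\gg0$. By constructing suitable bundles $E$, L\^e \cite[Theorem 1.2]{Le} and Benoist and Voisin \cite[Theorem 0.4]{BV} deduced that, for any $\omega$, every class has a multiple which is a \emph{difference} of classes of symplectic submanifolds. As $k$ has to be large, the submanifolds obtained in this way have classes close to the ray dual to $[\omega]^{n-d}$.

Conjecture \ref{conj} itself is understood for surfaces. It holds for $d=1$ and $n\geq3$ by work of L\^e \cite{Le} and Li \cite[Theorem 1]{Li}, and Hamilton \cite{Hamilton} disproved it for $d=1$ and $n=2$. To our knowledge, it was open for every pair $(n,d)$ with $2\leq d\leq n-2$.

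\subsection{The main result}

We prove the conjecture for all these pairs. No rationality assumption on $[\omega]$ is needed.

\begin{thm}\label{main}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, let $2\leq d\leq n-2$, and let $A\in H_{2d}(M,\Z)$ satisfy $\langle\omega^d,A\rangle>0$. Then there exists $m\geq1$ such that $mA$ is the class of connected symplectic submanifolds of $M$ with infinitely many distinct Euler characteristics.
\end{thm}

The restriction on the codimension is necessary: the conjecture fails for $d=n-1$ and every $n\geq2$ (Remark \ref{codim2}). It is trivial for $d=0$ and $d=n$. So, for $n\geq2$, Conjecture \ref{conj} holds for a pair $(n,d)$ if and only if $d\neq n-1$.

\subsection{Strategy of proof}

By Gromov's $h$-principle, it suffices to find a smooth submanifold $N\subset M$ carrying \emph{some} symplectic form in the class $[\omega]|_N$, which is formally compatible with $\omega$. There are two difficulties.

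The first is to construct a closed symplectic manifold mapping to $M$ with the correct classes. This is done in Section \ref{sec3}, one stratum of a normal crossings divisor at a time. We fill in each stratum by the theorem of Eliashberg and Murphy \cite{EM}. This creates overtwisted concave ends, which become fillable on a branched double cover. The approach is in the spirit of \cite[\S6]{Eliashberg}. The closest earlier result is the domination theorem of Fine and Panov \cite{FP}, in which the symplectic class is not prescribed.

The second is that $N$ must embed in codimension $2c=2n-2d$. Its tangent bundle must then be of the form $TM-E$, where $E$ has rank $c$ and its Euler class is the self-intersection of $N$. When $c$ is small, this is a strong constraint, which branched covers destroy. We restore it in Section \ref{sec4} by one more cover, of fixed degree and arbitrarily high ramification, whose parameters solve a system of Hilbert--Kamke type. The embedding is then obtained by ambient surgery.

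Sections \ref{sec1} and \ref{sec2} contain the topological and the symplectic tools, respectively.

\section{Vector bundles and smooth embeddings}\label{sec1}

From now on $2\leq d\leq n-2$ and $c=n-d$. The letter $X$ denotes a compact connected submanifold of $M$ of codimension $0$, with nonempty boundary. A map is \emph{$j$-connected} if its relative homotopy groups vanish in degrees $\leq j$.

\subsection{Normal bordism}\label{parbordism}

Let $\zeta$ be a virtual complex vector bundle on $X$. A \emph{$\zeta$-manifold} is a compact manifold $N$ with a map $f:N\to X$ and a stable isomorphism of real bundles $TN\simeq f^*\zeta$. A symplectic form on an open subset of $N$ is \emph{adapted} if this isomorphism is homotopic there to a complex one. We often omit pull-backs from the notation.

Let $\Omega(X,\zeta)$ be the bordism group of closed $\zeta$-manifolds of dimension $2d$. The Atiyah--Hirzebruch spectral sequence and the finiteness of the positive stable stems show that $\Omega(X,\zeta)\otimes\Q=H_{2d}(X,\Q)$, and that the order of the torsion subgroup of $\Omega(X,\zeta)$ is bounded independently of $\zeta$. Let $e=e(X)\geq1$ kill all these torsion subgroups, as well as that of $K(X)$. We will use the following consequence.
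\begin{itemize}
\item[$(*)$] Two elements of $e\,\Omega(X,\zeta)$ with the same rational homology class are equal. So are two elements of $eK(X)$ with the same Chern character.
\end{itemize}

Let $E$ be a complex vector bundle of rank $c$ on $X$ with a nowhere vanishing section over $\partial X$. The zero locus of a generic extension of this section defines a class $\eu(E)\in\Omega(X,TM-E)$. By the Pontryagin--Thom construction, this group is the stable cohomotopy group of $(X,\partial X)$ twisted by $E$, and $\eu(E)$ is the Euler class of $E$ in that theory. In the latter form, it is defined for any finite pair and commutes with pull-backs.

An \emph{enlargement} $X^+$ of $X$ is obtained by attaching trivial $(d-1)$-handles to $X$ inside a small ball of an exterior collar. Thus $X^+\simeq X\vee S^{d-1}\vee\dots\vee S^{d-1}$. Bundles on $X$, and nowhere vanishing sections over $\partial X$, extend over the collar, so that $\eu(E)$ pushes forward to the Euler class of $E$ on $X^+$.

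\subsection{Bundles with prescribed Chern classes}

We need two facts from \cite[Proposition 2.1 and proof of Lemma 2.2]{BV}.
\begin{enumerate}[(a)]
\item Given classes $\alpha_i\in H^{2i}(T,\Z)$, $1\leq i\leq c$, on a finite complex $T$, there exist $m\geq1$ and a bundle of rank $c$ with Chern classes $m\alpha_i$.
\item On a finite product of spaces $K(\Z,2i)$, every cohomology class of positive degree with finite coefficients is killed by the self-map $\mu_l$ induced by multiplication by a suitable $l\geq1$.
\end{enumerate}

\begin{prop}\label{bundle}
There exists $m_0\geq1$, depending only on $X$ and $c$, with the following property. Let $a\in H^2(X,\Z)$ and $u\in H^{2c}(X,\partial X,\Z)$, and let $k$ and $m$ be multiples of $m_0$. Then there is a bundle $E$ of rank $c$ on $X$ with total Chern class $1+ka+mu$, and a nowhere vanishing section over $\partial X$ with relative Euler class $mu$, such that $E-c\in K(X)$ and $\eu(E)$ are divisible by $e$.
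\end{prop}

\begin{proof}
Let $T'$ and $T''$ be finite skeleta of $K(\Z,2)$ and $K(\Z,2c)$ of large dimension, with tautological classes $h$ and $\iota$. Set $T=T'\times T''\supset T'\times\{*\}=T'$, and take the maps $\mu_l$ cellular on both factors. By (a), there is a bundle $\cE$ of rank $c$ on $T$ with total Chern class $1+m_0h+m_0\iota$, for some $m_0$. Replacing $\cE$ by $\mu_l^*\cE$ only multiplies $m_0$ by $l$.

As $c\geq2$, the Euler class of $\cE|_{T'}$ vanishes. The further obstructions to a nowhere vanishing section over $T'$ have finite coefficients, so by (b) we may assume that such a section exists. Since $T'$ is a retract of $T$, the cohomology of $(T,T')$ injects into that of $T$. In particular, the relative Euler class is $m_0\iota$.

The reductions modulo $e$ of $\cE-c$ and of the cohomotopy Euler class of $\cE$ live in (twisted) cohomology theories with finite coefficient groups. If one of them vanishes on the $(i-1)$-skeleton, the obstruction to its vanishing on the $i$-skeleton is an ordinary class of degree $i$ with constant finite coefficients. Applying (b) repeatedly, we may assume that both vanish on the $2n$-skeleton. Now pull $\cE$ back by a cellular map $(X,\partial X)\to(T,T')$ classifying $(\frac k{m_0}a,\frac m{m_0}u)$.
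\end{proof}

\subsection{Monomial bundles}\label{parmonomial}

A bundle is \emph{monomial} if it is presented as $V=\pi_*\ell$, where $\pi$ is a finite covering and $\ell$ is a line bundle. Thus $V$ is locally a sum of line bundles, well defined up to order. We use metrics and connections coming from $\ell$. For $\mu\in\Z$, set $V^{(\mu)}=\pi_*\ell^{\mu}$, so that $\ch_j(V^{(\mu)})=\mu^j\ch_j(V)$. Squaring the coordinates gives a proper map $V\to V^{(2)}$, denoted by $v\mapsto v^2$. These maps are familiar from the proof of the Adams conjecture \cite{BG}.

If $V$ is monomial of rank $r$ on $X$, and $s$ is a generic section of $V^{(2)}$ over a $\zeta$-manifold $N$, then $\{v\in f^*V: v^2=s\}$ is a $(\zeta+V-V^{(2)})$-manifold. This construction induces a homomorphism
\begin{equation}\label{square}
\Omega(X,\zeta)\to\Omega(X,\zeta+V-V^{(2)})
\end{equation}
which multiplies homology classes by $2^r$.

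\begin{prop}\label{monomial}
Let $A\in H_{2d}(M,\Z)$. There exist $X\subset M$ carrying a positive multiple of $A$, an integer $r\geq 1$, and a lattice $\Lambda$ of full rank in $\bigoplus_{j\geq1}H^{2j}(M,\Q)$, such that for every $v\in\Lambda$, the class $r+v|_X$ is the Chern character of a monomial bundle on $X$.
\end{prop}

\begin{proof}
Choose a homogeneous basis of $\bigoplus_{j\geq1}H^{2j}(M,\Q)$ such that, for each of its elements $\beta$, there are bundles $V_\beta^\pm$ on $M$ of the same rank $r_\beta$ with Chern characters $r_\beta\pm\beta$. Let $\mathcal F\to M$ parameterize decompositions of all the $V^\pm_\beta$ into unordered orthogonal lines. Its fiber $F$ is a product of quotients of unitary groups by normalizers of maximal tori. Hence $F$ has the rational homology of a point.

Let $K=K(\Q,2c)$. The projection $F_+\wedge K\to K$ is a map of simply connected spaces. It is an isomorphism on integral homology, because the reduced homology of $K$ is rational. It is therefore a homotopy equivalence. So the class dual to $A$ is represented by a map $M\to K$ which lifts to a section of the fiberwise smash product $\mathcal F_+\wedge K$. Over the open set where this map avoids the base point, we get a section of $\mathcal F$. Choose $X$ in this open set, so large that the rest of $M$ is sent to a contractible neighborhood of the base point. Then $X$ carries a multiple of $A$, and all the $V_\beta^\pm$ are monomial on $X$. As $F$ is connected, we may connect $X$ by $1$-handles. We may also remove a small ball from it.

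The $(j-1)$-th finite difference of $x^j$ is $j!\,x$ plus a constant. Hence every multiple of $j!$ is a sum of $2^j$ terms $\pm\mu^j$ with $\mu\in\Z$. For $\beta$ of degree $2j$, it follows that every class in $2^jr_\beta+\Z\, j!\,\beta$ is the Chern character of a sum of bundles $(V_\beta^\pm)^{(\mu)}$. Let $\Lambda$ be spanned by the classes $j!\,\beta$.
\end{proof}

\subsection{Ambient surgery}

The next proposition is proven by a classical method; compare \cite{Quinn}.

\begin{prop}\label{embed}
Let $E$ be as in \S\ref{parbordism}, with $\eu(E)\neq0$. Let $f:N\to X$ be a closed $(TM-E)$-manifold of class $\eu(E)$, with $f$ a $d$-connected map. Then, up to a homotopy of its structure, $N$ is the zero locus of a transverse section of $E$.
\end{prop}

\begin{proof}
Let $Z$ be the zero locus of a transverse section $s$ extending the given one. We claim that if $i\leq d$ and $Z\to X$ is $(i-2)$-connected, then any surgery of the $(TM-E)$-manifold $Z$ along an $i$-sphere can be realized by modifying $s$.

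Let $C$ be the complement of a tubular neighborhood of $Z$. As $2c\geq4$, the map $s/|s|$ from $C$ to the sphere bundle $S(E)$ is bijective on $\pi_1$. By the Thom isomorphism, the map $(X,C)\to(D(E),S(E))$ induces $H_{*-2c}(Z)\to H_{*-2c}(X)$ on homology with coefficients in $\Z[\pi_1X]$. So $C\to S(E)$ is $(i+2c-3)$-connected, hence $(i+1)$-connected.

The surgery data include an extension $\delta:D^{i+1}\to X$ of the sphere. Trivialize $\delta^*E$ as a real bundle, with first vector $e_1$, and push the sphere off $Z$ in the direction $e_1$. Then $(\delta,e_1)$ defines an element of $\pi_{i+1}(S(E),C)=0$. After a homotopy, the interior of $\delta$ thus avoids $Z$, and $s$ is a positive multiple of $e_1$ along it. Since $2(i+1)<2n$, we may take $\delta$ to be an embedding. Along the boundary, its normal bundle is framed by the framing of the sphere in $Z$ and by $e_1^\perp$. The structure on the trace of the surgery is a stable extension of this framing over the disc. It comes from a genuine extension, since the rank $2n-i-1$ is at least $i+3$. We obtain coordinates $(x,y,z)\in\R^{i+1}\times\R^{2d-i}\times\R^{2c-1}$ near the disc in which, after a homotopy creating no zeros, $s=(1-|x|^2,z)$. Subtracting from the first component a bump function in $(y,z)$, cut off in the region $|x|>1$, performs the surgery. This proves the claim.

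By the claim and surgery below the middle dimension \cite[Theorem 1.2]{Wall}, we may assume that $Z\to X$ is $d$-connected. Choose a bordism $T$ from $Z$ to $N$, and make $T\to X$ a $d$-connected map by interior surgeries. The pairs $(T,Z)$ and $(T,N)$ are then $(d-1)$-connected. As $\dim T=2d+1\geq5$, handle trading gives a decomposition of $T$ with handles of indices $d$ and $d+1$ only. All its level manifolds map to $X$ by $(d-1)$-connected maps, so the claim applies to each handle in turn.
\end{proof}

\section{Symplectic branched covers}\label{sec2}

\subsection{Estimated transversality}

Let $(U,\sigma)$ be a symplectic manifold with a compatible almost complex structure $J$, and let $L$ be a Hermitian line bundle with curvature $-2\pi i\sigma$. Norms are taken in the metric $k\,\sigma(\cdot,J\cdot)$, where $k\to\infty$. Sections $s_k$ are \emph{approximately holomorphic} if $s_k$, $\nabla s_k$, $\nabla^2s_k$ are $O(1)$, and $\db s_k$, $\nabla\db s_k$ are $O(k^{-1/2})$. They are \emph{uniformly transverse} along a submanifold $T$ if, for some $\eta>0$, the map $\nabla(s_k|_T)$ has a right inverse of norm $\leq1/\eta$ wherever $|s_k|\leq\eta$. At such points, its restriction to any real hyperplane has norm $\geq\eta$: compose it with a unit covector killing the image of the normal direction.

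\begin{thm}[Mohsen, Auroux]\label{transv}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item Given finitely many compact submanifolds of $U$, possibly with boundary, there are approximately holomorphic sections of $L^k$, for $k\gg0$, which are uniformly transverse along each of them.
\item If $U$ is closed, the $Q_i$ are monomial bundles and the $n_i$ are positive integers, then $\bigoplus Q_i\otimes L^{n_ik}$ has approximately holomorphic sections, for $k\gg0$, such that every subset of their local components is uniformly transverse along $U$.
\end{enumerate}
\end{thm}

Part (i) follows by applying the main theorem of \cite{Mohsen} repeatedly, with smaller and smaller perturbations. (A submanifold with boundary is contained in a closed submanifold of $U\times\bC$ of the same dimension.) Part (ii) is \cite[Theorem 1.1]{Auroux2} for the stratification by coordinate subspaces.

We also recall the computation behind the Lefschetz theorems of \cite{Donaldson,Auroux1}. Set $d^c\psi=-d\psi\circ J$. For a section $\Phi$ of a Hermitian bundle with curvature $R$ on an almost complex manifold, one has $d^c|\Phi|^2=2\im\langle\nabla\Phi,\Phi\rangle-4\im\langle\db\Phi,\Phi\rangle$. Hence, for a unit vector $w$,
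\begin{equation}\label{levi}
dd^c|\Phi|^2(w,Jw)=4|\partial_w\Phi|^2-2\langle iR(w,Jw)\Phi,\Phi\rangle+O\big(|\db\Phi||\nabla\Phi|+|d^\nabla\db\Phi||\Phi|\big).
\end{equation}
At a critical point of $|\Phi|^2$, the left side is the sum of the values of the Hessian on $w$ and $Jw$. If it is negative on a subspace of complex dimension $q$, then the Hessian has at least $q$ negative eigenvalues. This property persists under a small perturbation to a Morse function.

\subsection{Square roots in monomial bundles}

\begin{prop}\label{roots}
Let $N$ be a closed $\zeta$-manifold of dimension $2d$ with an adapted symplectic form $\sigma$. Let $L$ be a line bundle on $X$ whose pull-back has curvature $-2\pi i\sigma'$, where $\sigma'$ is symplectic and compatible with an almost complex structure $J$ tamed by $\sigma$. Fix monomial bundles $V_i$ on $X$ and numbers $\lambda_i\in\Q_{>0}$, and set $\cV=\bigoplus V_i\otimes L^{\lambda_ik}$.

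For $k$ large and divisible, $\cV^{(2)}$ has a section $s$ over $N$ such that $N'=\{v^2=s\}$ is smooth, the projection $p:N'\to N$ is $d$-connected, and $N'$ has an adapted symplectic form in the class $p^*[\sigma]$.
\end{prop}

\begin{proof}
Take $s$ from Theorem \ref{transv} (ii). Let $B\subset f^*\cV$ be the disc bundle of a fixed radius $\rho$, with $\rho^2$ much larger than $\sup|s|$. The connection endows $B$ with a metric and an almost complex structure. The section $\Phi=v^2-s$ over $B$ satisfies $\db\Phi=-\db s$. It is uniformly transverse along $B$. Indeed, where $\Phi$ is small, horizontal vectors give a bounded right inverse for the components with $|s_i|\leq\eta$. For the other components, $|v_i|$ is bounded below, and we use $2v_i\,dv_i$.

By \eqref{levi} applied to the tautological section, $dd^c|v|^2(w,Jw)=4|w^{\rm vert}|^2+O(|w^{\rm hor}|^2)$. So, for a small $\eps>0$ independent of $k$, the form $k\sigma+\eps\, dd^c|v|^2$ tames $J$ uniformly on $B$. As $\nabla\Phi$ is uniformly surjective and nearly complex linear along $N'$, this form restricts to an adapted symplectic form on $N'$. We divide it by $k$.

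Now multiply the metric of $\cV^{(2)}$ over $B$ by $\exp(-\eps|v|^2)$, keeping the operator $\db$. This adds $\frac\eps2dd^c|v|^2$ to $iR$, so $iR(w,Jw)$ becomes uniformly positive. For small $\eps$, the function $|\Phi|^2$ still increases radially along $\partial B$. At a critical point outside $N'$, one has $\langle\partial\Phi,\Phi\rangle=O(k^{-1/2}|\Phi|)$, so $|\Phi|$ is bounded below by transversality. The space $\{w:\partial_w\Phi\in\bC\Phi\}$ has complex dimension $\geq d+1$, and $\partial\Phi=O(k^{-1/2})$ on it. Thus \eqref{levi} is negative on this space. It follows that $B\simeq N$ is obtained from $N'$ by attaching cells of dimension $\geq d+1$.
\end{proof}

\subsection{Hypersurfaces with prescribed concave boundary}\label{parcap}

Donaldson's construction was extended to manifolds with contact boundary by Presas \cite{Presas}. We need a version in which the boundary of the hypersurface is fixed before $k$ is chosen.

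Let $(W,\sigma,J,L)$ be as in Theorem \ref{transv}, with $W$ compact of dimension $2q$. Assume that $\partial W$, which may be empty, is the lower end of a collar $[t_0-3\delta,t_0+3\delta]\times Y$, with $t_0>3\delta$, on which the following holds. The bundle $L$ is trivial, with connection $d-2\pi i\,t\alpha$, where $\alpha$ is a contact form on $Y$. The structure $J$ is independent of $t$, preserves $\xi=\ker\alpha$, and sends $\partial_t$ to the Reeb field. Let $\varphi:Y\to\bC$ be a function which, viewed on the collar, is a $J$-holomorphic submersion near its zeros.

Set $Y_0=\{t_0\}\times Y$ and $\Gamma_0=\{t_0\}\times\varphi^{-1}(0)$. Let $s_k$ be approximately holomorphic sections of $L^k$, uniformly transverse along $W$, $Y_0$ and $\Gamma_0$. Define
$$s=\chi_1s_k+\chi_2\,G\varphi,\qquad G=\exp\big(-\pi k(t^2-t_0^2)\big).$$
Here the cut-off function $\chi_1(t)$ rises from $0$ to $1$ on $[t_0-2\delta,t_0-\delta]$, and $\chi_2(t)$ falls from $1$ to $0$ on $[t_0+\delta,t_0+2\delta]$. Near $\partial W$, the section $s$ is a positive multiple of $\varphi$.

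\begin{prop}\label{cap}
There exists $\eta>0$ such that, for $k\gg0$, one has $|\nabla s|\geq\eta$ and $\db s=O(k^{-1/2})$ wherever $|s|\leq\eta$. If moreover $k$ is even, the double cover $\{w^2=s\}\to W$ is $q$-connected.
\end{prop}

\begin{proof}
Outside the region $t\leq t_0+\delta$, the difference $s-s_k$ is exponentially small. In this region,
\begin{equation}\label{nabla}
\nabla s=\nabla(\chi_1s_k)+G\,d\varphi-2\pi kt\,G\varphi\,(dt+i\alpha).
\end{equation}
The form $dt+i\alpha$ has type $(1,0)$, and $\db\varphi$ vanishes near the zeros of $\varphi$. This gives the first of the following estimates, and the second follows by evaluating \eqref{nabla} on $\partial_t$:
\begin{equation}\label{estimates}
|\db s|\leq Ck^{-1/2}(1+|s|),\qquad |G\varphi|\leq Ck^{-1/2}(1+|\nabla s|).
\end{equation}

Suppose that $s$ and $\nabla s$ both tend to $0$ at points $x_k$, which must lie in this region. We pass to subsequences freely. By \eqref{estimates}, $G\varphi=O(k^{-1/2})$. If $k^{-1/2}G\to\infty$, then $\varphi\to0$, so $G\,d\varphi|_\xi$ is unbounded, which contradicts \eqref{nabla}. So $G=O(k^{1/2})$. Consequently $\chi_1=1$ and $s_k\to0$ at $x_k$.

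If $k^{1/2}G\to0$, then $\nabla s_k\to0$, contradicting transversality along $W$. Hence $|t-t_0|=O(k^{-1}\log k)$, and the rescaled distance from $x_k$ to $Y_0$ tends to $0$. If $k^{-1/2}G\to0$, then $\nabla s_k|_\xi\to0$, contradicting transversality along $Y_0$. So $G$ is comparable to $k^{1/2}$. Then $\varphi=O(k^{-1})$, and the rescaled distance from $x_k$ to $\Gamma_0$ tends to $0$. Now \eqref{nabla} shows that $\nabla s_k\to0$ on $\xi\cap\ker d\varphi$, contradicting transversality along $\Gamma_0$. This proves the first assertion.

At a critical point of $|s|^2$ outside $Z=s^{-1}(0)$, one has $|\partial s|=|\db s|$. Together with \eqref{estimates}, this shows that $\nabla s$ and $\chi_2G\varphi$, and hence $d^\nabla\db s$, are $O(k^{-1/2})$ there. In particular $|s|>\eta$, and \eqref{levi} shows that the index is at least $q$. Along $\partial W\setminus Z$, the function $|s|^2$ increases outwards. So $W$ is obtained from $Z$ by attaching cells of dimension $\geq q$. The double cover is obtained from $Z$ by attaching two lifts of each cell, and the two lifts of a $q$-cell have the same attaching map. The second assertion follows.
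\end{proof}

\subsection{An overtwisted manifold with a fillable double cover}

The filling below is an instance of the relation between fibrations and spinal open books \cite{LVW}. Commutators were used to construct such fillings in \cite{BVHM}.

\begin{prop}\label{ot}
For $q\geq2$, there exist a closed overtwisted contact manifold $(Y,\alpha)$ of dimension $2q-1$, a stable complex framing of $Y$, and $J$ and $\varphi$ as in \S\ref{parcap}, with the following property. For small $\eps>0$, the contact manifold
$$Y'=\{w^2=\varphi\}\subset\big(Y\times\bC,\ \alpha+\eps\im(\bar w\,dw)\big)$$
bounds a Liouville domain $F$ over which its induced stable complex framing extends, and the pair $(F,Y')$ is $(q-1)$-connected.
\end{prop}

\begin{proof}
Let $\Sigma$ be the fiber of the Lefschetz fibration $z_1^3-3z_1+z_2^2+\dots+z_q^2$, truncated and made trivial near its boundary. Its monodromies are Dehn twists $\tau_1,\tau_2$. The differential of the fibration stably trivializes the vertical tangent bundle away from the critical points. So $\tau_1$ and $\tau_2$ preserve a stable complex framing of $\Sigma$, up to homotopy relative to $\partial\Sigma$.

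By the braid relation, the commutator $\tau=[\tau_1^{-1},\tau_1\tau_2]$ is symplectically isotopic to $\tau_1^{-1}\tau_2$. Let $Y$ be the open book with page $\Sigma$ and monodromy $\tau$. It is a negative stabilization, hence overtwisted (see \cite[Theorem 1.1]{CMP}; the case $q=2$ is classical). Concretely, $Y$ is obtained by rounding the corners of the union of the mapping torus of $\tau$ and of $\partial\Sigma\times\Delta$, where $\Delta$ is the unit disc. It has a projection $z:Y\to\Delta$, and $\alpha=\lambda+C\im(\bar z\,dz)$. Here $C$ is large, and $\lambda$ is a fiberwise Liouville form, pulled back from $\Sigma$ near $\partial\Sigma$. Set $\varphi=z^5-2^{-5}$. On $\partial\Sigma\times\Delta$ the Reeb field is that of $\partial\Sigma$, so we can choose $J$ for which $z$ is holomorphic near the zeros of $\varphi$.

As $\tau$ is a commutator, its mapping torus extends to an exact symplectic $\Sigma$-bundle over a torus with one hole $S_1$. The vertical tangent bundle of this extension has a stable complex framing which is constant near $\partial\Sigma$. Together with the framing of $\Delta$, it defines the framing of $Y$.

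The surface $S=\{w^2=z^5-2^{-5}\}\subset\Delta\times\bC$ has genus two, and its boundary is the connected double cover of $\partial\Delta=\partial S_1$. This cover extends to a map $S\to S_1$, sending both handles to the handle of $S_1$. Let $F\to S$ be the pull-back of the $\Sigma$-bundle. Then $\partial F=Y\times_\Delta S=Y'$. The contact form of $Y'$ is $\lambda+\mu$, where $\mu=C\im(\bar z\,dz)+\eps\im(\bar w\,dw)$ is a Liouville form on $S$. The form $\lambda+C'\mu$ is contact on $Y'$ for all $C'\geq1$, and makes $F$ a Liouville domain for $C'\gg0$. By Gray's theorem, $F$ fills $Y'$. The framing of $Y'$ is the sum of the vertical framing and of the framing of the plane curve $S$, and both extend over $F$. Finally, $F$ has only handles of index $\leq q$, which gives the last assertion.
\end{proof}

As framed bordism groups are finite in positive degrees, a nonempty union of copies of $Y$ bounds a framed manifold $B$. Extend $\varphi$ generically to $B$. After replacing $(B,\varphi)$ by several copies of itself, we may assume for the same reason that $\{w^2=\varphi\}\subset B\times\bC$ is framed bordant, relative to its boundary, to a union of copies of $F$. We call $B$ the \emph{block} of dimension $2q$.

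\section{Construction of symplectic manifolds}\label{sec3}

\subsection{Statement}

\begin{prop}\label{model}
Let $A\in H_{2d}(X,\Z)$ satisfy $\langle\omega^d,A\rangle>0$, and let $b\geq1$. There exist $g\in bK(M)$ of rank $0$, an enlargement $X^+$, and a closed $(TM+g)$-manifold $f:N\to X^+$ such that:
\begin{enumerate}[\upshape(i)]
\item the class of $N$ comes from an element of $b\,\Omega(X,TM+g)$ whose homology class is a positive integral multiple of $bA$;
\item the map $f$ is $d$-connected;
\item $N$ has an adapted symplectic form in the class $f^*[\omega]$.
\end{enumerate}
\end{prop}

We will use the following two theorems.

\begin{thm}[{Eliashberg--Murphy \cite[Theorem 1.1]{EM}}]\label{EM}
Let $V$ be a connected almost symplectic cobordism of dimension $2q\geq4$ between nonempty contact manifolds. Assume that a component of the negative boundary is overtwisted and, if $q=2$, that so is a component of the positive boundary. Then the almost symplectic structure is homotopic, relative to the boundary, to that of a Liouville cobordism.
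\end{thm}

Given closed cooriented submanifolds $D_i$ of codimension $2$ in general position in an oriented manifold, call a symplectic form \emph{positive} if it restricts on each $D_I=\bigcap_{i\in I}D_i$ to a symplectic form inducing the given orientation. This includes the ambient manifold $D_\varnothing$. Call it \emph{orthogonal} if moreover the symplectic normal planes of the $D_i$ are pairwise orthogonal where they meet.

\begin{thm}[{Farajzadeh Tehrani--McLean--Zinger \cite[Theorem 2.13]{FMZ}}]\label{FMZ}
A smooth family of positive symplectic forms, parameterized by a closed ball, can be deformed by exact forms and through such families to a family of orthogonal forms.
\end{thm}

\subsection{Configurations}

As in \cite{Opshtein}, we handle irrational classes by using several divisors. Write $[\omega]$ as a positive combination of first Chern classes of line bundles on $M$. We choose these classes so close to the ray of $[\omega]$ that any product of $d$ of them is positive on $A$. Let $(L_i)$ be the family of these line bundles, each repeated $d+1$ times. For $|I|\leq d$, the class $[\omega]$ is then a positive combination of the $c_1(L_i)$ with $i\notin I$. Let $X_I\to X$ be the torus bundle associated with $(L_i)_{i\notin I}$.

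A \emph{configuration} is a closed $(TM+g)$-manifold $f:N\to X$, with $g\in bK(M)$ of rank $0$, which satisfies Proposition \ref{model} (i), together with sections $z_i$ of the $f^*L_i$ whose zero loci $D_i$ are in general position. Configurations with $g=0$ exist by \S\ref{parbordism}. The stratum $D_I$ is a $(TM+g-\sum_{i\in I}L_i)$-manifold, nonempty if $|I|\leq d$. Away from the other $D_i$, it maps to $X_I$. Set $D^j=\bigcup_{|I|=j}D_I$. We prove the following statement by descending induction on $j$.
\begin{itemize}
\item[$(P_j)$] There exist a configuration and a $1$-form $\gamma$ near $D^j$ such that $\sigma=f^*\omega+d\gamma$ is a positive adapted symplectic form, and $D_I\to X$ is $(d-|I|-1)$-connected for $|I|\geq j$.
\end{itemize}
We always deform the structure of $N$ so that it is complex linear where $\sigma$ is already defined. Two operations will be used on the strata with $|I|=j-1$.

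\emph{Surgery.} Any surgery of $D_I\setminus D^j$ over $X_I$ extends to a surgery of the configuration, along the same sphere. Indeed, the $L_i$ are trivialized over the handle, and the $z_i$ with $i\in I$ provide the missing normal coordinates. The other strata $D_H$ with $|H|\geq|I|$ are unchanged. We may thus replace a compact part of $D_I\setminus D^j$ by any manifold bordant to it over $X_I$, relative to the boundary.

\emph{Thickening.} Assume that $\sigma$ is orthogonal, and that $\gamma|_{D_I}$ has been extended over a larger compact domain of $D_I$, on which $f^*\omega+d\gamma$ is symplectic and adapted relative to $D^j$. Extend along this domain the normal planes of the $D_i$, for $i\in I$, and their area forms. These are contractible choices. They determine a form on $TN$ along the domain, as an orthogonal sum. By prescribing the normal derivatives of $\gamma$, we can extend $\gamma$ to a neighborhood so that $f^*\omega+d\gamma$ takes these values. The new form is positive and adapted near the domain, and orthogonal along it. This works with parameters.

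\begin{proof}[Proof of $(P_{d-1})$]
For $|I|=d$, the signed count of the points of $D_I$ is positive. We cancel the negative ones by surgery, and take a standard form $\sigma$ near the others. Next, make the surfaces $D_I$ with $|I|=d-1$ connected. The bundles $L_1^k$ and $L_1^{-k}$ are isomorphic over $\R$, so we may add $L_1^{-k}-L_1^k$ to $g$ without changing $N$. This class lies in $bK(M)$ for divisible $k$, because $L_1-1$ is nilpotent. For large $k$, the first Chern number of the stable complex structure of each $D_I$, which is even, becomes smaller than $\chi(D_I)$. Add trivial handles until these numbers are equal. Area forms on $D_I$ are then adapted. Choose one which extends $\sigma$ near $D^d$ and has total area $\int_{D_I}f^*\omega>0$, and thicken.
\end{proof}

\subsection{The inductive step}

Assume $(P_j)$, with $1\leq j\leq d-1$. We let $I$ run over the sets with $j-1$ elements, so that $D_I$ has dimension $2q$, where $q=d-j+1\geq2$.

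\medskip
\noindent\textbf{Step 1: concave neighborhoods.}
Choose closed forms $\omega_x$ on $M$ which depend affinely on their class $x\in H^2(M,\R)$, with $\omega_{[\omega]}=\omega$. Apply Theorem \ref{FMZ} near $D^j$ to the forms $f^*\omega_x+d\gamma$, for $x$ close to $[\omega]$. We get orthogonal forms $\sigma_x=f^*\omega_x+d\gamma_x$, and we drop the index when $x=[\omega]$. By orthogonality, there is a $\sigma$-compatible $J$ for which the $D_i$ are complex. After a homotopy of the $z_i$ fixing their zeros, $\nabla z_i$ is complex linear along $D_i$ near $D^j$.

The next argument is standard; compare \cite{McLean}. Write $\omega=\sum_{i\notin I}t_i\theta_i+d\beta$, where $t_i>0$ and $\theta_i$ is the Chern form of $L_i$. Then
$$\Theta=f^*\beta-\frac1{2\pi}\sum_{i\notin I}t_i\im\frac{\nabla z_i}{z_i}$$
is a primitive of $f^*\omega$ on $D_I\setminus D^j$. Let $\psi=\sum_{i\notin I}t_i\log|z_i|$. As $\db z_i=O(|z_i|)$, the primitive $\Theta+\gamma$ of $\sigma$ equals $-\frac1{2\pi}d^c\psi+O(1)$ near $D^j$. Its Liouville field is therefore $-\frac1{2\pi}\operatorname{grad}\psi+O(1)$. Since $|d\psi|\to\infty$ at $D^j$, the hypersurface $P=\{\psi=-C\}$ is of contact type for $C\gg0$, and the Liouville field points out of $V=\{\psi\geq-C\}\subset D_I$.

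\medskip
\noindent\textbf{Step 2: filling in the strata.}
Add to $V$ the double of the block $B$, mapped to a point of $X_I$, and let $B_I$ be one half of it. From now on, $V$ does not include the interior of $B_I$, and $W_I$ is the complement of this interior in $D_I$. Thus $V$ is a cobordism from copies of $Y$ to $P$.

If $q=2$, we make one more modification. Contact $(+1)$-surgery on a Legendrian unknot in a Darboux ball of $P$, stabilized once with each sign, yields an overtwisted manifold $P'$ and a Weinstein cobordism from $P'$ to $P$ (see \cite{DGS}). Its first Chern class evaluates on the new $2$-sphere to the rotation number, up to sign, and this is $0$. So the structure of $P$ over $X_I$ extends to it as an adapted one. We insert this cobordism, followed by its reverse, at the top of $V$. What follows is then done below $P'$.

By surgery, make $V\to X_I$ a $q$-connected map.

\begin{lem}
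The map $W_I\to X$ is $q$-connected.
\end{lem}

\begin{proof}
The groups $\pi_1W_I$ and $\pi_1X$ are both the quotient of $\pi_1V=\pi_1X_I$ by the meridians of the $D_i$ with $i\notin I$. It remains to consider homology with coefficients in $\Z[\pi_1X]$. For disjoint sets $H\supset I$ and $H'$, consider the map from $(D_H\cap W_I)\setminus\bigcup_{i\in H'}D_i$ to the torus bundle associated with $(L_i)_{i\in H'}$. Let $\kappa(H,H')$ be the degree up to which its relative homology vanishes. For $i\notin H\cup H'$, the Gysin sequences give
\begin{align*}
\kappa(H,H'\cup i)&\geq\min\big(\kappa(H,H'),\ \kappa(H\cup i,H')+1\big),\\
\kappa(H,H')&\geq\min\big(\kappa(H,H'\cup i),\ \kappa(H\cup i,H')+2\big).
\end{align*}
By $(P_j)$ and the first inequality, $\kappa(H,H')\geq d-|H|-1$ for $H\neq I$. Starting from the complement $H'$ of $I$, the second inequality then gives $\kappa(I,\varnothing)\geq q$.
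\end{proof}

The only obstruction to reducing the stable complex structure of $V$ to an almost complex structure, relative to $\partial V$, is an integer. It is half the difference between the Euler characteristic and the relative top Chern number (see \cite{Sutherland}). Connected sums with the framed boundaries $\partial(S^q\times D^{q+1})$ and $\partial(S^{q-1}\times D^{q+2})$ change it by $(-1)^q$ and $(-1)^{q-1}$, so we can make it vanish. After these sums, we have a $q$-connected map
\begin{equation}\label{wedge}
W_I\to X\vee S^{q-1}\vee\dots\vee S^{q-1}.
\end{equation}

Theorem \ref{EM} now gives a Liouville form $\lambda$ on $V$. After scaling it down and inserting a piece of the symplectization of $P$, we may assume that $\lambda=\Theta+\gamma$ near $P$. Extend $\gamma$ over $W_I$ as $\lambda-\Theta$, and extend $\gamma_x$ by cutting off $\gamma_x-\gamma$. Then thicken, with $x$ as a parameter.

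We may assume that $f$ and the $z_i$ with $i\notin I$ are constant near $B_I$. Near $\partial W_I$, we use the other $z_i$ as normal coordinates, and we take for $\gamma_x$ the sum of $t\alpha$ and of the standard Liouville form of $\bC^I$.

\medskip
\noindent\textbf{Step 3: the branch locus.}
For $x$ close to $[\omega]$, we now have symplectic forms $\sigma_x$ near $W=\bigcup W_I$, which are orthogonal along $W$. Choose compatible structures $J_x$, continuous in $x$, for which all the strata are complex at the points of $W$. Near $\partial W_I$, we take the product of the structure of Proposition \ref{ot} with $\bC^I$. Fix a rational $x$ such that $\sigma$ tames $J_x$. A multiple of $x$ is the first Chern class of a line bundle $L$ on $M$. Using $\gamma_x$, we get a connection on $f^*L$ whose Chern form is the same multiple of $\sigma_x$. After rescaling $t$, it is as in \S\ref{parcap} near $\partial W_I$.

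Apply Theorem \ref{transv} (i) to the $W_I$, to the submanifolds $Y_0$ and $\Gamma_0$ of their collars, and to the $D_H$ with $|H|\geq j$. Modify the resulting sections as in \S\ref{parcap}, by terms independent of the normal coordinates. For $k$ large and divisible, Proposition \ref{cap} gives a section $s$ of $f^*L^{2k}$ with the following property: at the points of $W$, its zero locus cuts every stratum transversally, in a subspace which is nearly complex, hence symplectic for $\sigma$. Multiply $s$ by a positive function so that $s=\varphi$ near $\partial W_I$. Extend it to $N$ by $\varphi$ near the $B_I$, and generically elsewhere.

\medskip
\noindent\textbf{Step 4: the double cover.}
Let $p:N'=\{w^2=s\}\to N$. By \eqref{square}, and as $L^k-L^{2k}\in bK(M)$, this is again a configuration. Following \cite{Gompf}, set near $p^{-1}(W)$
$$\gamma'=p^*\gamma+\eps\nu,\qquad \nu=\rho\im\langle\nabla w,w\rangle,\qquad\sigma'=p^*\sigma+\eps\,d\nu.$$
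Here $\rho$ is a positive function and $\nabla$ is a unitary connection, chosen so that $\nu=t\im(\bar w\,dw)$ near $\partial W_I$. On a stratum of $N'$ of dimension $2h$,
$$\sigma'^{\,h}=(p^*\sigma)^h+\eps h\,(p^*\sigma)^{h-1}\wedge d\nu+O(\eps^2).$$
The first term is nonnegative, and vanishes only where $w=0$. At such a point, the tangent space is the sum of that of the branch locus and of the $w$-line, so the second term is positive. Hence $\sigma'$ is positive along the compact set $p^{-1}(W)$ for small $\eps$. It is adapted, because $N'$ is a symplectic hypersurface of a disc bundle in $f^*L^k$ for the form given by the same formula.

By the choice of the block, we can replace $p^{-1}(B_I)$ by copies of $F$ through surgeries. Near its boundary, $\gamma'$ is the sum of $t(\alpha+\eps\im(\bar w\,dw))$ and of the standard form of $\bC^I$. By Proposition \ref{ot}, after scaling down $F$, it extends over $F\times\bC^I$ as the primitive of an adapted symplectic form. As the map to $X$ is constant there, we have obtained the form required in $(P_{j-1})$.

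It remains to check connectivity. For $|H|\geq j$, the map $p^{-1}(D_H)\to D_H$ is $(d-|H|)$-connected, by the closed case of Proposition \ref{cap}. By the same proposition, the composition of $p^{-1}(W_I)\to W_I$ with \eqref{wedge} is $q$-connected. It remains so after the copies of $F$ are attached, since $(F,Y')$ is $(q-1)$-connected. The new stratum therefore maps to $X$ by a $(q-1)$-connected map. This proves $(P_{j-1})$.

\begin{proof}[Proof of Proposition \ref{model}]
Take the configuration produced by the last step of the induction, in which $I=\varnothing$ and $q=d$. The form $\sigma$ is defined on all of $N$, and we have just seen that $N$ has a $d$-connected map to the target $X^+$ of \eqref{wedge}. The summands $\partial(S^{d-1}\times D^{d+2})$ bound over $X^+$. So the class of $N$ over $X^+$ is the image of its class over $X$.
\end{proof}

\section{Construction of symplectic submanifolds}\label{sec4}

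\subsection{A Diophantine lemma}

Kamke's key theorem \cite[Kernsatz]{Kamke} provides an integer $a\geq1$ and real numbers $0<i_j<i'_j$, for $2\leq j\leq n$, with the following property. If $y_1,\dots,y_n$ are multiples of $a$, with $y_1$ large and $i_jy_1^j<y_j<i'_jy_1^j$, then there are finitely many integers $x_l\geq0$ such that $y_j=\sum_lx_l^j$ for $1\leq j\leq n$.

\begin{lem}\label{dioph}
For every integer $r\geq1$, there exist $\lambda_0,\dots,\lambda_h\in\Q_{>0}$, with $h\geq n$ and $\lambda_0,\dots,\lambda_n$ distinct, such that
$$r\sum_{i\leq n}\lambda_i^j+\sum_{i>n}\lambda_i^j=\frac1{2^j-1}\qquad\text{for }1\leq j\leq n.$$
\end{lem}

\begin{proof}
Let $\mathcal S\subset\Q^n$ be the additive semigroup generated by the vectors $v(\lambda)=(\lambda,\dots,\lambda^n)$ with $\lambda\in\Q_{>0}$. Kamke's inequalities, with $y_1>0$, define an open set $O\subset\R^n$ having $0$ in its closure. By weighted scaling, $O\cap\Q^n\subset\mathcal S$.

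The right sides of our equations form the vector $\sum_{i\geq1}v(2^{-i})$. By the inverse function theorem, $\mathcal S$ is dense in an open neighborhood $O'$ of $\sum_{i=1}^nv(2^{-i})$. For large $l$ and small distinct rationals $\lambda_0,\dots,\lambda_n$, the rational vector
$$y=\sum_{i\geq1}v(2^{-i})-\sum_{n<i\leq l}v(2^{-i})-r\sum_{i\leq n}v(\lambda_i)$$
lies in $O'$. So the open set $O'\cap(y-O)$ is nonempty, and contains some $y'\in\mathcal S$. Then $y-y'\in O\cap\Q^n$, and hence $y\in\mathcal S$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use Gromov's $h$-principle in the following form (see \cite[3.4.2]{Gromov} and \cite[Theorem 12.1.1]{EMi}). Let $(N,\sigma)$ be a closed symplectic manifold, and let $f:N\to M$ be an embedding of codimension $\geq4$ with $f^*[\omega]=[\sigma]$. If $df$ is homotopic, through injective bundle maps, to one that pulls back $\omega$ to $\sigma$, then $f$ is isotopic to an embedding that pulls back $\omega$ to $\sigma$.

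\medskip
\noindent\textbf{The choices.}
Their order matters. Let $X$, $r$ and $\Lambda$ be as in Proposition \ref{monomial}, and let $e=e(X)$. After replacing $A$ by a multiple, we may view it as a class on $X$. Let $u\in H^{2c}(X,\partial X,\Z)$ be its dual, whose image in $H^{2c}(M,\Z)$ we also denote by $u$. Let $\lambda_0,\dots,\lambda_h$ be given by Lemma \ref{dioph} applied to $er$, and set $r'=(n+1)er+h-n$. Let $b$ be a multiple of $e$ and of the integer $m_0$ of Proposition \ref{bundle}, sufficiently divisible in terms of these data.

Proposition \ref{model} gives $g\in bK(M)$ and a symplectic manifold $N\to X^+$ of class $m_1A$, with $b\mid m_1$. Set $m=2^{r'}m_1$. Perturbing $[\omega]$ to a rational class, we find a line bundle $L$ on $M$ as in Proposition \ref{roots}. Its class $a=c_1(L)$ satisfies $\langle a^d,A\rangle>0$. Finally, let $k$ be large and divisible, and let $E$ be the bundle with total Chern class $1+ka+mu$ given by Proposition \ref{bundle}.

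\medskip
\noindent\textbf{Correcting the tangent bundle.}
By Newton's formulas, $\ch_j(E)$ is a universal polynomial in $ka$ and $mu$, which reduces to $(ka)^j/j!$ when $u=0$. We can therefore write
\begin{equation}\label{target}
\sum_{j=1}^n\frac{\ch_j(E)+\ch_j(g)}{2^j-1}=\sum_{j=1}^n\frac1{2^j-1}\frac{(ka)^j}{j!}+\sum_{l=0}^n\beta_l\frac{(ka)^l}{l!},
\end{equation}
where the $\beta_l$ are universal rational combinations of the classes $(mu)^j$ and $\ch_j(g)$ with $j\geq1$. In particular, they do not depend on $k$. Let $v_0,\dots,v_n$ solve the Vandermonde system
$$\sum_{i=0}^n\lambda_i^l\,v_i=\beta_l\qquad(0\leq l\leq n).$$
The coefficients of this system were fixed before $b$, and both $m$ and $g$ are divisible by $b$. So $v_i\in e\Lambda$ if $b$ was chosen divisible enough. For $i\leq n$, let $V_i$ be a sum of $e$ copies of a monomial bundle on $X$ with Chern character $r+v_i/e$. For $i>n$, let $V_i$ be the trivial line bundle. These bundles do not depend on $k$ either.

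The bundle $\cV=\bigoplus V_i\otimes L^{\lambda_ik}$ has rank $r'$, and $\ch(\cV)-r'$ is the right side of \eqref{target}. Hence $\cV^{(2)}-\cV$ and $E-c+g$ have the same Chern character. For divisible $k$, both lie in $eK(X)$, so they are equal by $(*)$. We fix a stable complex isomorphism
$$TM+g+\cV-\cV^{(2)}\simeq TM-E\qquad\text{over }X.$$
Proposition \ref{roots} now gives a $(TM-E)$-manifold $N'$, with a $d$-connected map to $X^+$ and an adapted symplectic form whose class is the pull-back of $[\omega]$. In particular, $N'$ is connected.

\medskip
\noindent\textbf{Embedding.}
As \eqref{square} is a homomorphism, the class of $N'$ comes from an element of $e\,\Omega(X,TM-E)$ with homology class $mA$. By $(*)$, this element is $\eu(E)$. Proposition \ref{embed}, applied to $X^+$, embeds $N'$ in $M$ with normal bundle $E$. The resulting real isomorphism $TN'\oplus E\simeq TM|_{N'}$ is stably homotopic to a complex one, since the symplectic form is adapted. As $2n\geq\dim N'+4$, it is itself homotopic to a complex one, and hence to a unitary one. Gromov's theorem then isotopes $N'$ to a symplectic submanifold of $M$, of class $mA$.

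Finally, $\chi(N')=\langle c_d(TM-E),mA\rangle$ is a polynomial in $k$ with leading term $(-k)^dm\langle a^d,A\rangle$, while $m$ does not depend on $k$. So it takes infinitely many values.\qed

\begin{rmk}\label{codim2}
Let $M=S^2\times T^{2n-2}$, with $n\geq2$, and let $x$ and $y$ be the classes of the symplectic forms of the two factors. The class $A$ dual to $2y-x$ has positive volume, and $A\cdot[S^2]<0$. A symplectic hypersurface is $J$-holomorphic for some compatible $J$. By \cite{Gromov85}, a $J$-holomorphic sphere of class $[S^2]$ passes through any point outside it, and this sphere meets the hypersurface nonnegatively. So no positive multiple of $A$ is the class of a symplectic submanifold.
\end{rmk}

\end{document}
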